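\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\A}{\mathcal A}
\newcommand{\F}{\mathcal F}
\newcommand{\I}{\mathcal I}
\newcommand{\g}{\mathbf g}
\newcommand{\s}{\mathbf s}
\newcommand{\e}{\mathbf e}
\newcommand{\SPT}{\mathrm{SPT}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ad}{Ad}

\begin{document}
\title{The classification of symmetry protected topological phases of three-dimensional spin systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider symmetry protected topological (SPT) phases of quantum spin systems on $\Z^3$ with an on-site unitary action of a finite group $G$. We assign to each phase an index in $\Hom(G,\I)$, where $\I$ is a group of two-dimensional invertible phases, and prove that the phases with vanishing index are in bijection with $H^4(G,U(1))$. The group cohomology classification in three dimensions is therefore complete for every perfect group. For a general group, all phases have finite order, and only torsion in $\I$ can give rise to further phases. We assume no translation invariance, tensor network form or symmetric entangler.
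\end{abstract}
\maketitle

\section{Introduction}

Two gapped Hamiltonians with a common symmetry may be joined by a gapped path, and yet by no gapped path that keeps the symmetry. This gives rise to the symmetry protected topological (SPT) phases of Gu and Wen \cite{GW}. For spin systems in $d$ dimensions with a finite on-site symmetry $G$, Chen, Gu, Liu and Wen \cite{CGLW} built a model from each class in $H^{d+1}(G,U(1))$. They proposed that these models represent every phase exactly once.

To prove such a classification one has to show that the models lie in different phases, and that there are no other phases. For spin chains the first task was solved by Ogata's index \cite{O1} and the second in \cite{O2,KSY}. Bourne and Ogata \cite{BO} extended the index to fermionic chains. In two dimensions an $H^3(G,U(1))$-valued index was constructed in \cite{O3,S1}. Bols, De Roeck, De Wilde and Carvalho \cite{BDDC} showed that it is complete among states with a symmetric entangler. In three dimensions, homotopy theoretic invariants can be drawn from Kubota's spectrum of invertible states \cite{Ku}. However, we know of no published theorem showing, for any non-trivial group, that a list of three-dimensional phases is exhaustive.

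The index of \cite{BO} has several layers, which record what is bound to the domain walls of the symmetry. The same structure is expected in every dimension \cite{CLV,X,GJF}, and it explains the difficulty. A domain wall in three dimensions can carry a two-dimensional invertible phase, and these phases have not been classified. They are conjectured to form a copy of $\Z$, detected by the chiral central charge \cite{Ki}. See \cite{S2,S3} for rigorous results.

In this paper we prove that the phase carried by the domain walls is the only obstruction to the group cohomology classification in three dimensions. It defines a homomorphism from $G$ to an abelian group. For perfect groups it must vanish, and we obtain a complete classification without knowing the two-dimensional phases.

\subsection{Setting and outline}

We fix a finite group $G$ and identify $U(1)$ with $\T=\mathbb R/2\pi\Z$. Distances on $\Z^3$ are taken in the maximum norm. We write $B_r(x)$ for a ball and $X^r$ for the $r$-neighbourhood of a set $X$. A non-increasing function $f\ge0$ is \emph{rapid} if $f(r)=O(r^{-k})$ for all $k$. The letter $f$ always denotes a rapid function, which may change from line to line.

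A spin system is an algebra $\A=\bigotimes_{x\in\Z^3}\mathrm M_{d_x}$ with $\sup_xd_x<\infty$, together with a unitary representation of $G$ on each $\mathbb C^{d_x}$. We write $\A_X$ for the subalgebra of a region and $g(A)$ for the action of $g\in G$. Automorphisms act on states by $\alpha\omega=\omega\circ\alpha^{-1}$. A state is \emph{trivial} if it is a product of $G$-invariant vectors. To \emph{add ancillas} is to stack with a trivial state.

Given a pure product state $\Omega$, let $n_x$ be the projection onto the orthogonal complement of its vector at $x$. We also write $\Omega$ for its GNS vector. For any state $\omega$ and any region $X$,
\begin{equation}\label{gentle}
\big\|\omega-\omega|_{X^c}\otimes\Omega|_X\big\|\le4\Big(\sum_{x\in X}\omega(n_x)\Big)^{1/2}.
\end{equation}

An element $A$ is \emph{$f$-localized} at $x$ if $\|A\|\le f(0)$ and $A$ lies within $f(r)$ of $\A_{B_r(x)}$ for all $r$. A \emph{path} $\alpha$ is a family of self-adjoint \emph{terms} $\Phi_x(t)$, measurable in $t\in[0,1]$ and $f$-localized at $x$ for a single $f$. A family of paths is \emph{uniform} if one $f$ serves for all of them. For finite $\Lambda$, let $U^\Lambda$ be the time-one propagator of $\sum_{x\in\Lambda}\Phi_x(t)$. The automorphism $\lim_\Lambda\Ad U^\Lambda$ is again denoted by $\alpha$. Finite depth circuits with gates of bounded diameter are regarded as paths.

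Paths are multiplied by concatenation and inverted by running them backwards. The path $\alpha_X$ keeps only the terms with $x\in X$, so that $(\alpha\beta)_X=\alpha_X\beta_X$ and $(\alpha^{-1})_X=(\alpha_X)^{-1}$. The path ${}^g\alpha$ has the terms $g(\Phi_x(t))$. A path is \emph{invariant} if each of its terms is $G$-invariant.

\begin{defn}
Two $G$-invariant states are \emph{equivalent} if an invariant path maps one to the other, after adding ancillas and identifying the two systems by on-site unitary intertwiners. A $G$-invariant state is an \emph{SPT state} if it becomes equivalent to a trivial state when $G$ is replaced by the trivial group. We denote by $\SPT(G)$ the set of equivalence classes of SPT states. It is a commutative monoid under stacking.
\end{defn}

Our main result is the following. The abelian group $\I$ in the statement does not depend on $G$.

\begin{thm}\label{main}
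For every finite group $G$, the monoid $\SPT(G)$ is an abelian group and there is an exact sequence
\[
0\longrightarrow H^4(G,U(1))\overset{\iota}{\longrightarrow}\SPT(G)\overset{\kappa}{\longrightarrow}\Hom(G,\I).
\]
Here $\iota$ is given by the group cohomology states, $\I$ is the group of two-dimensional invertible phases of Definition \ref{walls}, and $\kappa$ records the phases carried by the domain walls.
\end{thm}

\begin{cor}\label{maincor}
Let $m$ be the exponent of $G/[G,G]$.
\begin{enumerate}
\item[(i)] If $G$ is perfect, then $\SPT(G)\cong H^4(G,U(1))$.
\item[(ii)] In general, the $m$-fold stack of any SPT state is equivalent to a group cohomology state. Every phase has order dividing $m|G|$, and $\iota$ is an isomorphism on $p$-primary parts for each prime $p\nmid m$.
\item[(iii)] If $\I$ has no torsion, then $\SPT(G)\cong H^4(G,U(1))$ for all finite $G$.
\end{enumerate}
\end{cor}

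The index $\kappa$ is defined in Section \ref{sec:index} and the map $\iota$ in Section \ref{sec:coh}. Section \ref{sec:dis} contains the main construction. We divide space into large cubes, give each cube a label in $G$, and disentangle the state cell by cell in a way that depends equivariantly on the labels. What remains is a phase factor depending on the labels. We use this construction in Section \ref{sec:complete} to show that states with $\kappa=0$ are cohomology states, and in Section \ref{sec:distinct} to show that $\iota$ is injective. Locality estimates are collected in Appendix \ref{app:lr}. Appendix \ref{app:newton} turns approximate equivalences into exact ones.

Several ideas are taken from earlier work. The construction is a rigorous form of the decorated domain wall picture \cite{CLV}, and auxiliary $G$-valued spins play a similar role in \cite{SS}. The descent in Section \ref{sec:coh} is that of Else and Nayak \cite{EN}, written with local chain complexes as in \cite{KS}. Lemma \ref{cut} is a quantitative form of the split property argument for chains \cite{M,KSY}. Appendix \ref{app:newton} takes the place of a gap stability theorem such as \cite{MZ}.

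\begin{rem}[Scope of the result]
Our equivalence relation is the usual one for gapped phases. An invariant path transports an invariant gapped Hamiltonian without closing the gap. Conversely, a smooth gapped path of invariant Hamiltonians yields an invariant path by automorphic equivalence \cite{MO}.

For groups that are not perfect, we fall short of the full conjecture of \cite{CGLW}: we do not prove that $\I$ is torsion free. We also treat only spin systems with unitary symmetry. For fermions, the $\Z_2$-index of \cite{BO} obstructs Lemma \ref{cut}, and further layers are expected.
\end{rem}

\section{The domain wall index}\label{sec:index}

\subsection{Walls and pumps}

The group $G$ plays no role in this subsection. Let $\mathfrak H$ be the set of half-spaces $H=\{x:x_j\ge k\}$ with $j\in\{1,2,3\}$ and $k\in\Z$. We write $\partial H$ for the plane $x_j=k-\frac12$.

\begin{defn}\label{walls}
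Let $\Omega$ be a pure product state. A \emph{wall} is a family of states $(\chi_H)_{H\in\mathfrak H}$, obtained from $\Omega$ by a uniform family of paths, such that
\[
\chi_H(n_x)\le f(d(x,\partial H)).
\]
A uniform family of paths $(\eta^H)_{H\in\mathfrak H}$ is \emph{confined} if its terms satisfy
\[
\Omega\big(\Phi^H_x(t)^2\big)\le f(d(x,\partial H)).
\]
Two walls are equivalent if a confined family maps one to the other, after stacking with pure product states and identifying the systems and their product states on-site. The classes form a commutative monoid under stacking. We denote its group of invertible elements by $\I$.
\end{defn}

Thus an element of $\I$ is a uniform family of two-dimensional invertible states, one on each lattice plane, up to uniform deformation. An on-site automorphism that fixes $\Omega$ is generated by terms that annihilate $\Omega$, so it does not change the class of a wall.

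We call a path $\beta$ a \emph{pump} if $\beta\Omega=\Omega$. By Lemma \ref{lr}(ii), $\beta_H$ acts almost as $\beta$ deep inside $H$ and almost as the identity deep inside $H^c$. Hence $\partial\beta:=(\beta_H\Omega)_{H\in\mathfrak H}$ is a wall.

\begin{lem}\label{pump}
For pumps $\beta$ and $\beta'$ on the same system, $[\partial(\beta\beta')]=[\partial\beta][\partial\beta']$. In particular $[\partial\beta]$ belongs to $\I$, with inverse $[\partial(\beta^{-1})]$.
\end{lem}
\begin{proof}
Take two copies of the system and let $F_x$ be the swap at $x$. The terms $s_x=\frac\pi2(1-F_x)$ annihilate $\Omega\otimes\Omega$ and generate the global swap. Let $\eta^H$ be the path with terms $(\beta_H\otimes\mathrm{id})(s_x)$. Then
\[
\eta^H\big(\beta_H\Omega\otimes\beta'_H\Omega\big)=\beta_H\beta'_H\Omega\otimes\Omega .
\]
The term of $\eta^H$ at $x$ is localized at $x$ and annihilates $\beta_H\Omega\otimes\Omega$. By \eqref{gentle}, this state is within $f(r)$ of $\Omega\otimes\Omega$ on $B_{r/2}(x)$, where $r=d(x,\partial H)$. So the family $(\eta^H)$ is confined. The last statement follows from $(\beta\beta^{-1})_H=\mathrm{id}$.
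\end{proof}

\subsection{The index of an SPT state}

Let $\psi$ be an SPT state. After adding ancillas there is a path $\alpha$ that maps $\psi$ to a pure product state. Adding at each site the representation $\overline{\mathbb C^{d_x}}\oplus\mathbb C$, we may assume that every site has an invariant vector. After an on-site rotation we then have $\alpha\psi=\Omega$ with $\Omega$ trivial. We call such a path $\alpha$ a \emph{disentangler}. Each ${}^g\alpha$ is a disentangler as well, so $\beta_g={}^g\alpha\,\alpha^{-1}$ is a pump. We set
\[
\kappa(\psi)(g):=[\partial\beta_g].
\]

\begin{thm}\label{kappa}
The map $\kappa(\psi):G\to\I$ is a homomorphism that depends only on the class of $\psi$. The resulting map $\kappa:\SPT(G)\to\Hom(G,\I)$ is additive under stacking.
\end{thm}
\begin{proof}
Since $g$ acts on-site and fixes $\Omega$, we have $[\partial({}^g\beta)]=[\partial\beta]$ for every pump. The paths $\beta_{gh}$ and ${}^g\beta_h\,\beta_g$ induce the same automorphism after truncation to any $H$. So $\kappa(\psi)$ is a homomorphism by Lemma \ref{pump}.

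Let $\alpha'$ be another disentangler with the same $\Omega$, and put $\gamma=\alpha'\alpha^{-1}$. Then $\beta'_g$ has the same truncations as ${}^g\gamma\,\beta_g\,\gamma^{-1}$, and hence the same class as $\beta_g$. If $\gamma$ is instead an invariant path, then $\alpha\gamma^{-1}$ disentangles $\gamma\psi$, and it gives pumps with the same truncations as $\beta_g$.

Two trivial states of one system differ by an invariant on-site path $\rho$. Conjugation by $\rho$ identifies the data for $\psi$ and one trivial state with the data for $\rho\psi$ and the other. So the choice of $\Omega$ does not matter. Additivity and independence of ancillas follow from the definition.
\end{proof}

The vanishing of the index will be used in the following form.

\begin{lem}\label{faces}
Suppose that $\kappa(\psi)=0$ and let $\alpha$ be a disentangler. For $k\in G$ and $H\in\mathfrak H$, let $\mu^{k,H}$ be the path with the terms of $\alpha$ outside $H$ and those of ${}^k\alpha$ inside $H$. After adding ancillas on which $G$ acts trivially, there are confined families $(\eta^{k,H})_H$ with $\eta^{k,H}\mu^{k,H}\psi=\Omega$.
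\end{lem}
\begin{proof}
By Lemma \ref{lr}(iv), $\mu^{k,H}=\zeta_1({}^k\alpha)_H\alpha_{H^c}$ and $\alpha=\zeta_2\alpha_H\alpha_{H^c}$, where the terms of $\zeta_1$ and $\zeta_2$ decay in norm away from $\partial H$. Hence
\[
\mu^{k,H}\psi=\zeta_1(\beta_k)_H\zeta_2^{-1}\Omega=\zeta_3(\beta_k)_H\Omega,
\]
where $\zeta_3$ is the product of $\zeta_1$ and a conjugate of $\zeta_2^{-1}$. The terms of $\zeta_3$ decay in the same way, so it is confined. The wall $\partial\beta_k$ is trivial by assumption.
\end{proof}

\section{Group cohomology states}\label{sec:coh}

\subsection{Potentials}

A \emph{label set} is a set $L$ with a map to $\Z^3$ whose fibres have bounded size and whose image is within a bounded distance of every site. The group $G$ acts on configurations $\g\in G^L$ by left multiplication. We write $\e$ for the constant configuration $e$, and $\g_A$ for the configuration equal to $\g$ on $A\subset L$ and to $e$ elsewhere.

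A \emph{potential} is a formal sum $\theta=\sum_{x\in\Z^3}c_x$ of functions $c_x:G^L\to\T$, where $c_x$ depends only on the labels within a fixed distance of $x$. If $\g'$ and $\g$ differ at finitely many labels, the \emph{increment}
\[
\theta(\g',\g)=\sum_x\big(c_x(\g')-c_x(\g)\big)
\]
is defined. We identify potentials with the same increments and obtain a $G$-module $\F$. An invariant potential is an element of $\F^G$. Its individual terms $c_x$ need not be invariant.

By M\"obius inversion, a function $c$ of finitely many labels is uniquely a sum $\sum_Ac_A$, where $c_A$ depends only on the labels in $A$ and vanishes when one of them equals $e$. For a potential we put $\theta_A=\sum_x(c_x)_A$ for $A\neq\emptyset$. Explicitly,
\begin{equation}\label{mobius}
\theta_A(\g)=\sum_{A'\subset A}(-1)^{|A\setminus A'|}\,\theta(\g_{A'},\e).
\end{equation}
These coefficients determine $\theta\in\F$.

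\begin{thm}\label{class}
There is a surjective homomorphism $\theta\mapsto[\theta]$ from $\F^G$ to $H^4(G,\T)$ with the following properties.
\begin{enumerate}
\item[(i)] $[\theta]=0$ if and only if $\theta$ can be written with invariant terms $c_x$.
\item[(ii)] Let $\pi:G^{L'}\to G^L$ be equivariant, with each label of $\pi(\g)$ depending only on the labels of $\g$ within a fixed distance. Then $[\theta\circ\pi]=[\theta]$.
\item[(iii)] For each $N$ there is a $\delta>0$ such that the following holds. Suppose that every increment of $\theta$ at a single label depends on at most $N$ labels, and that the increments at the labels in some coordinate half-space have size at most $\delta$. Then $[\theta]=0$.
\end{enumerate}
\end{thm}
\begin{proof}
Let $C_k$ be the group of possibly infinite $k$-chains of the cubical complex on $\Z^3$, where the coefficient of a cell is a $\T$-valued function of the labels within a uniformly bounded distance of that cell. We claim that
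\begin{equation}\label{resolution}
0\to\T\to C_3\to C_2\to C_1\to C_0\to\F\to0
\end{equation}
is exact. The first map gives the constant multiples of the fundamental cycle, and the last map is summation.

The boundary map acts separately on each M\"obius component. For $A\ne\emptyset$, the $A$-component of a chain is supported in a box around $A$ whose size is bounded independently of $A$. It can be filled within the same box if it is a cycle of positive degree, or a $0$-chain with sum zero. The components with $A=\emptyset$ compute the locally finite homology of $\mathbb R^3$, which is $\T$ in degree three and zero otherwise. This proves the claim.

Choose for each cell a nearby label, and split its coefficient according to the value of that label. This writes $C_k$ as a direct sum of $|G|$ subgroups that $G$ permutes freely. So $C_k$ is an induced module and $H^j(G,C_k)=0$ for $j>0$. The four connecting maps of \eqref{resolution} now give an isomorphism
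\[
\F^G/\operatorname{im}(C_0^G)\cong H^4(G,\T).
\]
This defines $[\theta]$ and proves (i). Composition with $\pi$ is a map of resolutions that is the identity on $\T$, which proves (ii).

For (iii), first suppose that $\theta_A=0$ for all $A$ outside some half-space. We repeat the argument with chains supported within a bounded distance of that half-space. A half-space has no locally finite homology, so the term $\T$ is absent from \eqref{resolution}. Hence $\theta$ has invariant terms.

Now suppose that the increments are at most $\delta$ in a half-space $H$. By \eqref{mobius}, the coefficients $\theta_A$ with $A\subset H$ lift to real functions $\epsilon_A$ of size at most $2^N\delta$. At most $2^N$ non-zero coefficients involve a given label. For small $\delta$, the increments of the real potential $\sum_{A\subset H}\epsilon_A$ at labels deep inside $H$ are smaller than $\pi$ in size and congruent to those of $\theta$. They are therefore invariant. Averaging each $\epsilon_A$ over $G$ gives a potential $\bar\epsilon$ with invariant terms and the same increments at these labels. The previous paragraph applies to $\theta-\bar\epsilon$.
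\end{proof}

\subsection{The states}

Place a spin $\ell^2(G)$, with the left regular representation, at each label. Let $\Omega_+$ be the product of the uniform superpositions, which is a trivial state. For a potential $\theta=\sum c_x$, let $U_\theta$ be the diagonal path that multiplies by $\prod_xe^{ic_x}$. As an automorphism it depends only on $\theta\in\F$, and it commutes with $G$ if $\theta\in\F^G$. In that case
\[
\psi_\theta:=U_\theta\Omega_+
\]
is an SPT state, which we call a \emph{group cohomology state}. The wave function built in \cite{CGLW} from a cocycle is of this form.

\begin{lem}\label{iota}
The class of $\psi_\theta$ in $\SPT(G)$ depends only on $[\theta]$. The resulting map $\iota:H^4(G,\T)\to\SPT(G)$ is a homomorphism, and $\kappa\circ\iota=0$.
\end{lem}
\begin{proof}
Let $\theta$ and $\theta'$ be invariant potentials on $L$ and $L'$, and regard both as potentials on $L\sqcup L'$. This does not change their classes, by Theorem \ref{class}(ii). We have $\psi_\theta\otimes\psi_{\theta'}=\psi_{\theta+\theta'}$. If $[\theta]=[\theta']$, then $\theta'-\theta$ has invariant terms. So $U_{\theta'-\theta}$ is an invariant path from $\psi_\theta\otimes\Omega_+$ to $\Omega_+\otimes\psi_{\theta'}$.

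For the disentangler $U_\theta^{-1}$, the automorphism $(\beta_g)_H$ is diagonal, with potential $\sum_{x\in H}(c_x-gc_x)$. Since $\theta$ is invariant, the coefficients \eqref{mobius} of this potential vanish beyond a fixed distance from $\partial H$. They define a confined family that generates $(\beta_g)_H$. Hence $\kappa(\psi_\theta)=0$.
\end{proof}

\section{Disentanglers controlled by labels}\label{sec:dis}

Let $\ell$ be a large multiple of $40$. The \emph{grid planes} $x_j\in\ell\Z-\frac12$ divide space into cubes, with their faces, edges and vertices. In this section the label set is the set of cubes. A quantity is \emph{negligible} if it is bounded by a rapid function of $\ell$, uniformly in positions and configurations. We write $\approx$ for equality up to a negligible error in norm.

Consider paths $W_\g$ whose terms depend only on nearby labels, with propagators $U^\Lambda_\g$. If $\g'$ and $\g$ differ at finitely many cubes, the norm limit
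\[
u(\g',\g)=\lim_\Lambda U^\Lambda_{\g'}(U^\Lambda_\g)^*
\]
exists, and
\begin{equation}\label{cocycle}
W_{\g'}=\Ad u(\g',\g)\circ W_\g,\qquad u(\g'',\g)=u(\g'',\g')\,u(\g',\g).
\end{equation}
The aim of this section is to prove the following.

\begin{thm}\label{network}
Let $\psi$ be an SPT state with $\alpha\psi=\Omega$. For each $\ell$, let $\Sigma$ be a union of edges and let $V_\g$ be paths, uniform in $\ell$ and $\g$. Assume the following, with $f$ independent of $\ell$.
\begin{enumerate}
\item[(a)] $V_{h\g}={}^hV_\g$, and the term of $V_\g$ at $x$ depends only on the labels within distance $\ell$ of $x$.
\item[(b)] $(V_\g\psi)(n_x)\le f(d(x,\Sigma))$.
\item[(c)] For each edge $E\subset\Sigma$ there is a uniform, equivariant family of paths $V^E_\g$ that depends only on the four labels around $E$. It has the same terms as $V_\g$ within distance $\ell/5$ of the midpoint of $E$. Moreover $(V^E_\g\psi)(n_x)\le f(d(x,\overline E))$, where $\overline E$ is the line through $E$.
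\end{enumerate}
Then, after adding ancillas that do not depend on $\ell$, there are for all large $\ell$ circuits $C_\g$ of depth two and an invariant potential $\theta$ with the following properties. Here $W_\g=C_\g V_\g$, and $K$ is an absolute constant.
\begin{enumerate}
\item[(i)] $C_{h\g}={}^hC_\g$. Each gate has diameter at most $\ell$, lies within distance $\ell$ of $\Sigma$, and depends only on the labels within distance $3\ell$ of it.
\item[(ii)] $(W_\g\psi)(n_x)\approx0$ for all $x$.
\item[(iii)] Let $\g'$ differ from $\g$ at one cube. Up to a negligible error, $u(\g',\g)$ is supported within distance $K\ell$ of that cube, and
\[
u(\g',\g)\,\Omega\approx e^{i\theta(\g',\g)}\,\Omega .
\]
The increment $\theta(\g',\g)$ depends only on the labels within distance $K\ell$ of that cube.
\end{enumerate}
\end{thm}

We first show that a state concentrated along a line can be cut by a local unitary. In the next lemma we shift coordinates so that the origin is a point with half-integer coordinates. Let $M=\{x:|x|<m\}$, and let $M_\pm$ be its two halves $\pm x_1>0$.

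\begin{lem}\label{cut}
Let $\xi=\gamma\Omega$ for a path $\gamma$ on a system with $d_x\le d$. Suppose that $\xi(n_x)\le f(\max(|x_2|,|x_3|))$. Add an ancilla of dimension $d^2$ at each site. Then there is a unitary $w\in\A_M$ such that $(\Ad w)\xi$ is within $f'(m)$, in norm, of a state that is a product across the plane $x_1=0$. The rapid function $f'$ depends only on $f$ and the localization of $\gamma$.
\end{lem}
\begin{proof}
We may assume that $m$ is large. Divide $M^c$ into the set $O$ on which $|x_1|\le\max(|x_2|,|x_3|)$ and the remaining set $T$. On $O$ the distance to the axis is $|x|$. By \eqref{gentle}, replacing $\xi$ by $\Omega$ on $O$ causes an error rapid in $m$.

Apply to each term of $\gamma$ the trace-preserving conditional expectation onto the half-space $\pm x_1>0$ that contains its site. This gives a path $\gamma'$ whose term at $y$ differs from that of $\gamma$ by at most $f(|y_1|)$. On $T$ we have $|x_1|=|x|$. Lemma \ref{lr}(ii) therefore shows that $\xi$ and $\gamma'\Omega$ differ on $\A_T$ by an error rapid in $m$. The state $\gamma'\Omega$ is a product of pure states on the two half-spaces. Consequently
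\[
\big\|\xi|_{M^c}-\rho_-\otimes\rho_+\big\|\le\delta,
\]
where $\delta$ is rapid in $m$ and $\rho_\pm$ are states on the two halves of $M^c$. They are factor states, since the restriction of a pure state to a tensor factor is a factor state.

Write the GNS space of the pure state $\xi$ as $\mathcal H_M\otimes\mathcal K$, with $\A_{M^c}$ acting irreducibly on $\mathcal K$. Two factor states at distance less than $2$ are quasi-equivalent. Hence $\mathcal B(\mathcal K)$ is the tensor product of the factors generated by $\rho_-$ and $\rho_+$. Both are then of type I. So $\mathcal K=\mathcal K_-\otimes\mathcal K_+$, and $\rho_\pm$ are density operators on $\mathcal K_\pm$.

The density operator of $\xi|_{M^c}$ has rank at most $D=d^{|M|}$, because the ancillas are not entangled. The $D$ largest eigenvalues of $\rho_-\otimes\rho_+$ thus have sum at least $1-\delta$, and the same holds for each of $\rho_\pm$. We replace $\rho_\pm$ by states of rank at most $D$ at a cost $O(\delta)$. With the ancillas, each $\mathcal H_{M_\pm}$ has dimension at least $D$, so these states have purifications $\phi_\pm\in\mathcal H_{M_\pm}\otimes\mathcal K_\pm$. By Uhlmann's theorem, a unitary on $\mathcal H_M$ maps the vector of $\xi$ to within $O(\delta^{1/2})$ of $\phi_-\otimes\phi_+$.
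\end{proof}

\begin{proof}[Proof of Theorem \ref{network}]
Put $m=\ell/20$. We write each gate as $e^{-iA}$ with $\|A\|\le\pi$, so that it is a path.

\smallskip\noindent\textbf{(Edges)}
Let $E\subset\Sigma$ be an edge with midpoint $o$, and single out one of the four cubes around it. For the configurations in which this cube has label $e$, apply Lemma \ref{cut} to $V^E_\g\psi$ in the box of radius $m$ around $o$. Define the gate for all other configurations by equivariance. This is consistent because $G$ acts freely on the chosen label.

Let $w_\g$ be the layer formed by these gates, and put $\omega'=w_\g V_\g\psi$. By (c) and Lemma \ref{lr}(ii), the restriction of $\omega'$ to $B_{3m}(o)$ is, up to a negligible error, a product across the plane that bisects $E$.

\smallskip\noindent\textbf{(Vertices)}
Let $Q$ be the cube of side $\ell$ centred at a vertex $p$. We claim that $\omega'|_Q$ is pure up to a negligible error. Put $\gamma=V_\g\alpha^{-1}$ and $q_x=w_\g\gamma(n_x)$. Then $\omega'=w_\g\gamma\Omega$ and $\omega'(q_x)=0$. We compare $\omega'$ with $\sigma=\omega'|_Q\otimes\omega'|_{Q^c}$.

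For $d(x,Q)\le\ell$, approximate $\gamma(n_x)$ by an operator in the ball $B_{m/4}(x)$. There are three cases.
\begin{itemize}
\item The ball meets the box of an edge gate. Then $q_x$ is approximately supported in the corresponding $B_{3m}(o)$. This set is either disjoint from $Q$ or bisected by $\partial Q$.
\item The ball meets no such box and lies in $Q$ or in $Q^c$.
\item The ball meets no such box and crosses $\partial Q$. The edges meet $\partial Q$ only at their midpoints, so the ball has distance at least $m/4$ from $\Sigma$. By (b), $\omega'\approx\Omega$ on it.
\end{itemize}
In each case $\sigma\approx\omega'$ on the approximate support of $q_x$, so $\sigma(q_x)\approx0$. For $d(x,Q)>\ell$, we use instead the ball of radius $d(x,Q)/2$ and obtain $\sigma(q_x)\le f(d(x,Q))$.

Thus $\sum_x\sigma(q_x)\approx0$. By \eqref{gentle}, applied to $(w_\g\gamma)^{-1}\sigma$, we get $\sigma\approx\omega'$. If $\lambda_j$ are the eigenvalues of $\omega'|_Q$, the weight of the pure state $\omega'$ in $\sigma$ is $\sum_j\lambda_j^3$. Hence the largest eigenvalue is $\approx1$, which proves the claim.

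Up to a negligible error, $\omega'|_Q$ depends only on the labels within distance $3\ell$ of $Q$. If $p\in\Sigma$, choose a unitary in $\A_Q$, depending only on these labels, that maps the leading eigenvector to $\Omega|_Q$ up to a negligible error. As before, we make the choice when one fixed label is $e$ and extend by equivariance. If $p\notin\Sigma$, then $\omega'|_Q\approx\Omega|_Q$ by (b) and no gate is needed. These gates form the second layer of $C_\g$, and (i) and (ii) follow.

\smallskip\noindent\textbf{(Phases)}
Suppose that $\g'$ and $\g$ differ at one cube. Then $V_{\g'}$ and $V_\g$ differ in $O(\ell^3)$ terms, and the circuits differ in a bounded number of gates, all near that cube. Pass to the interaction picture and use Lemma \ref{lr}(i) and (ii). Up to a negligible error, $u(\g',\g)$ is then supported within distance $K\ell$ of the cube and depends only on the labels in that region.

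Now let $\g'$ and $\g$ differ at a bounded number of cubes. By \eqref{cocycle} and (ii), $u(\g',\g)$ maps a state that is $\approx\Omega$ on its support to another such state. Hence
\[
u(\g',\g)\,\Omega\approx e^{i\vartheta(\g',\g)}\Omega,\qquad\text{where }\ \vartheta(\g',\g)=\arg\Omega(u(\g',\g)).
\]
The function $\vartheta$ is $G$-invariant. Up to negligible errors, it is additive under composition, and its values for a change of one label depend only on the labels within distance $K\ell$.

Define $\vartheta_A$ by \eqref{mobius} with $\vartheta$ in place of $\theta$. Suppose that $A$ has bounded size and contains two cubes at distance more than $K\ell$. Then $\vartheta_A$ is a sum of second differences in these two labels, so it is negligible. Let $\theta_0$ be the sum of the $\vartheta_A$ over the sets $A$ in which no two cubes are this far apart. To compare $\theta_0$ with $\vartheta$ for a change of one label, we may set all labels further than $K\ell$ from it equal to $e$. M\"obius inversion then gives $\theta_0(\g',\g)\approx\vartheta(\g',\g)$.

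It remains to make $\theta_0$ invariant. For $h\in G$, the potential $h\theta_0-\theta_0$ has negligible increments at single labels. So its coefficients \eqref{mobius} are negligible, and it lifts to a real potential $\epsilon_h$ with negligible coefficients. The identity $\epsilon_{hk}=\epsilon_h+h\epsilon_k$ holds modulo $2\pi$. For large $\ell$ it therefore holds for the real increments. It follows that
\[
\theta=\theta_0+\frac1{|G|}\sum_{k\in G}\epsilon_k
\]
is invariant. This potential satisfies (iii).
\end{proof}

\section{States with vanishing index}\label{sec:complete}

In this section we prove the exactness of the sequence at $\SPT(G)$.

\begin{thm}\label{complete}
An SPT state $\psi$ with $\kappa(\psi)=0$ is equivalent to a group cohomology state.
\end{thm}

We begin by disentangling the cubes and their faces.

\begin{lem}\label{cubes}
If $\kappa(\psi)=0$, there are paths $V_\g$ satisfying the hypotheses of Theorem \ref{network}, with $\Sigma$ the union of all edges.
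\end{lem}
\begin{proof}
Take $\alpha$ and $\eta^{k,H}$ from Lemma \ref{faces}. Let $\alpha_\g$ be the path whose term at $x$ is that of ${}^g\alpha$, where $g$ is the label of the cube containing $x$.

Next we define a path $\eta_\g$. Given $x$, let $\partial H$ be the nearest grid plane, with ties broken by a fixed order of the coordinates. The site $x$ projects onto a face in $\partial H$. Let $g$ and $h$ be the labels of the cubes adjacent to this face in $H^c$ and $H$ respectively. The term of $\eta_\g$ at $x$ is that of ${}^g\eta^{g^{-1}h,H}$. We set $V_\g=\eta_\g\alpha_\g$, which satisfies (a).

To check (b), let $D=d(x,\Sigma)$ and let $t$ be the distance from $x$ to the nearest grid plane. Suppose first that $t\le D/10$. On $B_{D/10}(x)$, the path $V_\g$ has the same terms as ${}^g(\eta^{g^{-1}h,H}\mu^{g^{-1}h,H})$, which maps $\psi$ to $\Omega$. So (b) follows from Lemma \ref{lr}(ii).

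Now suppose that $t>D/10$. Inside the cube containing $x$, the path $\alpha_\g$ has the terms of a disentangler. Hence $(\alpha_\g\psi)(n_y)\le f(t)$ for $y\in B_{t/2}(x)$. The terms of $\eta_\g$ in this ball come from confined families and lie at distance at least $t/2$ from their planes. So (b) follows from Lemma \ref{lr}(iii).

For (c), keep only the two grid planes through $E$, and extend the four labels around $E$ to the four infinite quadrants. Define $V^E_\g$ by the same rules as $V_\g$. The two paths agree within distance $\ell/5$ of the midpoint of $E$. The proof of (b) applies to $V^E_\g$ with $\overline E$ in place of $\Sigma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{complete}]
Take $W_\g$ and $\theta$ from Theorem \ref{network} and Lemma \ref{cubes}. Add one spin $\ell^2(G)$ at a site of each cube, in the state $\Omega_+$. Let $\mathcal W$ be the path that applies $W_\g$ when these spins are in the configuration $\g$. Its terms are $\sum_\g|\g\rangle\langle\g|\otimes\Phi_x^\g(t)$, where the sum runs over the values of the finitely many labels involved. They are invariant, because $W_{h\g}={}^hW_\g$. Thus $\psi$ is equivalent to
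\[
\Psi=\mathcal W(\Omega_+\otimes\psi).
\]

We claim that $\Psi'=U_\theta^{-1}\Psi$ is locally close to $\Omega_+\otimes\Omega$. On operators that are diagonal in the labels, $\Psi$ is the average of the states $W_\g\psi$ over uniformly distributed $\g$. So $\Psi'(n_x)=\Psi(n_x)\approx0$ for the original spins.

Let $X$ be the unitary that multiplies the label of one cube on the right by an element of $G$. Write $\g'$ for the image of $\g$. Then
\[
\mathcal W(X)=X\,u(\g',\g),\qquad U_\theta(X)=X\,e^{i\theta(\g',\g)},
\]
where the second factors are read as operators diagonal in the labels. We have $\Psi(\mathcal W(X))=1$. Parts (ii) and (iii) of Theorem \ref{network} give $\Psi(|u-e^{i\theta}|^2)\approx0$. Hence $\Psi'(X)=\Psi(U_\theta(X))\approx1$. The average of these unitaries $X$ over $G$ is the projection onto the uniform superposition at that cube. This proves the claim.

We have $\Psi'=\Theta(\Omega_+\otimes\Omega)$ with $\Theta=U_\theta^{-1}\mathcal W\alpha^{-1}$. In the sense of Appendix \ref{app:newton}, $\Theta$ has range $O(\ell)$ and a tail that does not depend on $\ell$. Indeed, $U_\theta$ and the controlled circuit have strict range $O(\ell)$, and Lemma \ref{lr}(i) applies to $\alpha$. For the controlled path $V_\g$, copy into an auxiliary register at each site the labels on which its term depends. The copying automorphism has strict range $O(\ell)$. It turns the controlled path into one that is uniform in $\ell$, to which Lemma \ref{lr}(i) applies. Undoing the copy and evaluating the registers in their initial state preserves the estimate.

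Fix $\ell$ so large that Theorem \ref{newton} applies to the invariant state $\Psi'$. It gives an invariant path from $\Psi'$ to $\Omega_+\otimes\Omega$. Apply the automorphism $U_\theta$ to each term of this path. Since $U_\theta$ commutes with $G$, the result is an invariant path from $\Psi$ to $\psi_\theta\otimes\Omega$.
\end{proof}

\section{Distinctness of the group cohomology states}\label{sec:distinct}

\begin{thm}\label{distinct}
If $\psi_\theta$ is equivalent to a trivial state, then $[\theta]=0$.
\end{thm}

From a trivialization of $\psi_\theta$ we will obtain pumps that depend on labels and have the phase $\theta$. We then use Theorem \ref{network} to switch these pumps off on a half-space.

\begin{proof}
By Lemma \ref{iota} we may assume that $\theta$ has one label at each site. After adding ancillas and applying an invariant on-site rotation, we have an invariant path $\gamma$ with
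\[
\gamma\Omega=\psi_\theta\otimes\Omega_1,\qquad \Omega=\Omega_+\otimes\Omega_1 .
\]

Write $\s$ for the configuration of the spins of $\psi_\theta$, and let $\mathbf a\in G^{\Z^3}$ be a second configuration. The joint potential $\theta(\mathbf a)-\theta(\s)$ has class zero by Theorem \ref{class}(ii). So it can be written as $\sum_x\lambda_x(\mathbf a,\s)$ with invariant terms, of some range $r_0$. For fixed $\mathbf a$, let $D_{\mathbf a}$ be the diagonal path with this potential, using invariant real lifts of the $\lambda_x$. Then $D_{\mathbf a}\psi_\theta=\Omega_+$. Hence $\Gamma_{\mathbf a}=D_{\mathbf a}\gamma$ is a pump for every $\mathbf a$, and $\Gamma_{h\mathbf a}={}^h\Gamma_{\mathbf a}$.

The wall of $\Gamma_\e$ need not be trivial. To cancel it, add a copy of the system on which $G$ acts trivially, and put
\[
\widehat\Gamma_{\mathbf a}=\Gamma_{\mathbf a}\otimes\Gamma_\e^{-1}.
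\]
These pumps are still equivariant. Let $H=\{x:x_3\ge0\}$. By Lemma \ref{pump}, after adding further ancillas with trivial action, there is a path $\eta$ confined to $\partial H$ such that $\eta(\widehat\Gamma_\e)_H\Omega=\Omega$.

Now introduce the cubes of side $\ell$. For a configuration $\g$ on the cubes, let $\pi(\g)_x$ be the label of the cube containing $x+(0,0,r_0)$. The terms of $(\widehat\Gamma_{\pi(\g)})_H$ then depend only on the labels of cubes in $H$. For $|x_3|\le\ell/2$, let the term of $\eta_\g$ at $x$ be that of ${}^g\eta$, where $g$ is the label of the cube containing $(x_1,x_2,0)$. The other terms of $\eta_\g$ are zero. We set
\[
V_\g=\eta_\g\,(\widehat\Gamma_{\pi(\g)})_H .
\]

We check the hypotheses of Theorem \ref{network} for $\psi=\Omega$, with $\Sigma$ the union of the edges in $\partial H$. Property (a) holds for large $\ell$. For (b), let $D=d(x,\Sigma)$ and $t=d(x,\partial H)$. We may assume that $D$ is large compared with $r_0$. If $t\le D/10$, then on $B_{D/10}(x)$ the path $V_\g$ has the terms of ${}^g(\eta(\widehat\Gamma_\e)_H)$ for some $g$. This path fixes $\Omega$, so Lemma \ref{lr}(ii) applies. If $t>D/10$, then $(\widehat\Gamma_{\pi(\g)})_H\Omega$ is close to $\Omega$ on $B_{t/2}(x)$, because $\widehat\Gamma_{\pi(\g)}$ is a pump. As $\eta$ is confined, Lemma \ref{lr}(iii) applies.

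For (c), an edge $E\subset\partial H$ borders two cubes of $H$. Extend their labels to the two sides of the vertical plane through $E$. Define $V^E_\g$ as above, now using the terms of ${}^g\eta$ at all heights. The proof of (b) applies with $\overline E$ in place of $\Sigma$.

Let $\theta'$ be the invariant potential given by Theorem \ref{network}, and let $\g'$ differ from $\g$ at one cube further than $10\ell$ from $\partial H$. If the cube lies outside $H$, then $W_{\g'}=W_\g$ and $u(\g',\g)=1$. If it lies in $H$, then only terms of $D_{\pi(\g)}$ change. These are diagonal, and their sum changes by the corresponding increment of $\theta(\mathbf a)-\theta(\s)$. Hence $u(\g',\g)$ is the scalar $e^{i\theta(\pi(\g'),\pi(\g))}$.

So $\theta'$ has negligible increments on one half-space, and $\theta'-\theta\circ\pi$ has negligible increments on another. The increments of both depend on a number of labels that is bounded independently of $\ell$. For large $\ell$, Theorem \ref{class}(iii) shows that both classes vanish. Therefore $[\theta]=[\theta\circ\pi]=0$.
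\end{proof}

\begin{proof}[Proof of Theorem \ref{main} and Corollary \ref{maincor}]
By Lemma \ref{iota} and Theorem \ref{distinct}, $\iota$ is an injective homomorphism with $\kappa\circ\iota=0$. By Theorem \ref{complete}, its image is the whole kernel of $\kappa$.

Since $\I$ is abelian, $\Hom(G,\I)=\Hom(G/[G,G],\I)$ is annihilated by the exponent $m$ of $G/[G,G]$. So the $m$-fold stack of any SPT state lies in the image of $\iota$, which is annihilated by $|G|$. Every element of $\SPT(G)$ thus has order dividing $m|G|$, and $\SPT(G)$ is a group. The cokernel of $\iota$ embeds in $\Hom(G,\I)$. This group has no $p$-torsion for $p\nmid m$, and it vanishes if $G$ is perfect or $\I$ is torsion free.
\end{proof}

\appendix
\section{Consequences of the Lieb--Robinson bound}\label{app:lr}

Part (i) of the following lemma is the Lieb--Robinson bound for rapidly decaying time-dependent interactions, see \cite{NSY,KS}. It holds for the evolution between any two times. We derive the other parts from it.

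\begin{lem}\label{lr}
For a uniform family of paths there is a rapid $f$ with the following properties. Let $\alpha$ and $\alpha'$ be members of the family, with terms $\Phi$ and $\Phi'$, and let $A\in\A_X$ with $X$ finite.
\begin{enumerate}
\item[(i)] $\alpha^{\pm1}(A)$ lies within $|X|f(r)\|A\|$ of $\A_{X^r}$. Moreover $\alpha^{\pm1}$ maps uniformly localized elements to uniformly localized elements.
\item[(ii)] With $\delta_y=\sup_t\|\Phi_y(t)-\Phi'_y(t)\|$,
\[
\|\alpha^{\pm1}(A)-\alpha'^{\pm1}(A)\|\le\|A\|\sum_{x\in X}\sum_y\delta_y^{1/2}f(|x-y|).
\]
\item[(iii)] Let $r\ge1$. If $\omega(n_y)\le\delta$ and $\Omega(\Phi_y(t)^2)\le\delta$ for all $y\in B_r(x)$ and all $t$, then $(\alpha\omega)(n_x)\le Cr^3\delta^{1/2}+f(r)$ for an absolute constant $C$.
\item[(iv)] For $H\in\mathfrak H$ we have $\alpha=\zeta\,\alpha_H\,\alpha_{H^c}$ as automorphisms. Here $\zeta$ belongs to a uniform family, and its term at $x$ has norm at most $f(d(x,\partial H))$.
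\end{enumerate}
\end{lem}
\begin{proof}
(ii) In Duhamel's formula, the site $y$ contributes a commutator of $\Phi_y-\Phi'_y$ with the evolved $A$. Its norm is at most $2\delta_y\|A\|$. By (i) it is also at most $\|A\|\sum_{x\in X}f(|x-y|)$. We take the geometric mean of the two bounds.

(iii) Discard the terms outside $B_{r/2}(x)$, and truncate each remaining term to the ball of radius $r/2$ around its site. By (ii) this changes $(\alpha\omega)(n_x)$ by at most $f(r)$. The new propagator $U$ lies in $\A_{B_r(x)}$ and satisfies $\|U\Omega-\Omega\|\le Cr^3\delta^{1/2}+f(r)$. By \eqref{gentle}, $\omega$ is within $Cr^{3/2}\delta^{1/2}$ of $\Omega$ on $B_r(x)$.

(iv) Let $\tau(t)=\alpha_H(t)\alpha_{H^c}(t)$ be the product of the two evolutions up to time $t$. It is generated by the terms $\tilde\Phi_x=\Phi_x$ for $x\in H$ and $\tilde\Phi_x=\alpha_H(t)(\Phi_x)$ for $x\notin H$. By (ii), $\|\Phi_x-\tilde\Phi_x\|\le f(d(x,\partial H))$. The evolution $\tau(t)^{-1}\alpha(t)$ is generated by the terms $\tau(t)^{-1}(\Phi_x-\tilde\Phi_x)$. Applying $\tau(1)$ to these terms gives $\zeta$.
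\end{proof}

\section{Removing small errors}\label{app:newton}

We say that an automorphism $\Theta$ has \emph{range $R$ and tail $f$} if the following holds. For every cube $X$ of side $s$, every $A\in\A_X$ and every $r\ge R$, both $\Theta(A)$ and $\Theta^{-1}(A)$ lie within $(s+r)^3f(r)\|A\|$ of $\A_{X^r}$.

\begin{thm}\label{newton}
For every rapid $f$ there are $q$ and $R_*$ with the following property. Let $\Omega$ be a trivial state and let $\Psi=\Theta\Omega$ be $G$-invariant, where $\Theta$ has integer range $R\ge R_*$ and tail $f$. If $\Psi(n_x)\le R^{-q}$ for all $x$, then an invariant path maps $\Psi$ to $\Omega$.
\end{thm}

The proof is a Newton iteration, of which the next lemma is one step.

\begin{lem}\label{step}
There is an absolute constant $p$ such that the following holds. Let $\Psi=\Theta\Omega$ be invariant, where $\Theta$ has integer range $R\ge2$ and tail $f$ with $f(R)\le1$. Put $\epsilon=\sup_x\Psi(n_x)^{1/2}$. Then there is a circuit $C$ of depth $64$ such that
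\[
\sup_x\,(C\Psi)(n_x)^{1/2}\le R^p\big(\epsilon^2+f(R)^{1/2}\big).
\]
Its gates are $e^{iA}$ with $A$ invariant, $\|A\|\le R^p\epsilon$, and $A$ supported in a cube of side $34R$.
\end{lem}
\begin{proof}
In this proof $O(\cdot)$ may contain a fixed power of $R$, and $\delta=f(R)$. Let $\xi$ be the GNS vector of $\Psi$. The group $G$ is implemented by unitaries that fix $\xi$.

Divide $\Z^3$ into cubes $B$ of side $10R$. Colour them by their position modulo $4$, and order the $64$ colours. Two cubes are adjacent if they touch, in which case their colours differ. Set
\[
P_B=\prod_{x\in B}(1-n_x),\qquad E_B=(1-P_B)\prod_{B'}P_{B'},
\]
where $B'$ runs over the cubes adjacent to $B$ that have an earlier colour. The projection $E_B$ is invariant and supported in a cube $\tilde B$ of side $30R$. The vector $z_B=(E_B-\Psi(E_B))\xi$ is invariant. We have $\|z_B\|=O(\epsilon)$ and $\Psi(E_B)=O(\epsilon^2)$.

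Use $\Theta$ to identify the GNS space of $\Psi$ with that of $\Omega$, and put $Y=\tilde B^R$. Since $\Theta^{-1}(E_B)$ is within $O(\delta)$ of $\A_Y$, the vector $z_B$ is within $O(\delta)$ of its projection $z\otimes\Omega_{Y^c}$. Here $z\perp\Omega_Y$ and $\|z\|\le\|z_B\|$. Consider the self-adjoint operator
\[
\Theta\big(i|z\rangle\langle\Omega_Y|-i|\Omega_Y\rangle\langle z|\big).
\]
Apply to it the trace-preserving conditional expectation onto $\A_{Y^R}$ and average over $G$. Call the result $A_B$. Then $\|A_B\|=O(\epsilon)$. Because $\xi$ and $z_B$ are invariant,
\[
iA_B\xi=-z_B+O(\delta).
\]
Operators $A_B$ of one colour have disjoint supports. Let $C$ be the circuit with gates $e^{iA_B}$ and one layer for each colour.

Fix $x$, in the cube $B_0$. Let $\mathcal N$ be a bounded set of cubes that contains $B_0$, its neighbours, and all cubes whose gates lie in the light cone of $x$. Expanding these gates to first order gives
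\[
(C\Psi)(n_x)^{1/2}\le\Big\|n_x\Big(1-\sum_{B\in\mathcal N}E_B\Big)\xi\Big\|+O(\epsilon^2+\delta).
\]
The operator on the right is a bounded function of $n_x$ and of the commuting projections $P_B$, for $B$ in or adjacent to $\mathcal N$. Call such a cube excited if $P_B=0$. If $n_x=1$, then $B_0$ is excited. If in addition the excited cubes are pairwise adjacent, then exactly one $E_B$ with $B\in\mathcal N$ equals $1$, and the operator vanishes.

The norm above is therefore bounded by a constant times a bounded sum of terms $\|(1-P_B)(1-P_{B'})\xi\|$ with $B$ and $B'$ distinct and not adjacent. Up to $O(\delta)$, the operators $\Theta^{-1}(P_B)$ and $\Theta^{-1}(P_{B'})$ have disjoint supports. Since $\Omega$ is a product state,
\[
\|(1-P_B)(1-P_{B'})\xi\|^2\le\Psi(1-P_B)\Psi(1-P_{B'})+O(\delta)=O(\epsilon^4+\delta).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{newton}]
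Put $R_k=10^{5k}R$ and $\Psi_0=\Psi$. We define $\Psi_{k+1}=C_k\Psi_k$ by applying Lemma \ref{step} at range $R_k$. This is possible for the following reason. The circuit $C_{k-1}\cdots C_0$ has strict range at most $R_k/4$. So $C_{k-1}\cdots C_0\Theta$ has range $R_k$ and tail $f(\cdot/2)$, with the same tail for every $k$. Writing $\epsilon_k=\sup_x\Psi_k(n_x)^{1/2}$, we obtain
\begin{equation}\label{recursion}
\epsilon_{k+1}\le R_k^p\big(\epsilon_k^2+f(R_k/2)^{1/2}\big).
\end{equation}

Take $q=2p+4$. For $R_*$ large, \eqref{recursion} gives $\epsilon_k\le R_k^{-p-2}$ by induction. If $\epsilon_k=O(R_k^{-s})$ with $s>p$, then \eqref{recursion} improves the exponent to $2s-p$. Hence $\epsilon_k$ decays faster than every power of $R_k$.

Run $C_k$ during a time interval of length $2^{-k-1}$, for $k=0,1,2,\dots$ in turn. The terms used in the $k$-th interval are invariant, have diameter at most $34R_k$, and have norm $O(2^kR_k^p\epsilon_k)$. They therefore form an invariant path. It maps $\Psi$ to the weak-$*$ limit of the states $\Psi_k$, which is $\Omega$.
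\end{proof}

\end{document}
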